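\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\Nm}{\mathrm N}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Power Savings for Generalized Periods]{Power Savings for Generalized Periods over Arbitrary Curves on Arithmetic Surfaces}
\author{Claude}
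\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $e_\la$ be a Hecke--Maass eigenfunction on a compact congruence surface. We prove that its $\nu$-th Fourier coefficient along any smooth curve is $O(\la^{-1/12+\eps})$ when $|\nu|/\la\le c<1$, and $O(\la^{1/12+\eps})$ for every $\nu$. No condition is placed on the curvature of the curve. For general curves only logarithmic decay was known. The Iwaniec--Sarnak sup-norm bound is the case of a geodesic circle with $\nu=0$, and for geodesic segments the result improves Marshall's exponent $1/18$ to $1/12$. The main step is an $L^1$ restriction estimate for the microlocal lift of $e_\la$, which rests on an incidence bound for translates of a curve in $SL_2(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact hyperbolic surface and let $e_\la$ satisfy
\[
-\Delta e_\la=\big(\tfrac14+\la^2\big)e_\la,\qquad \|e_\la\|_{L^2(M)}=1,\qquad \la\ge2 .
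\]
If $\gamma$ is a smooth closed unit-speed curve of length $|\gamma|$, the \emph{generalized periods} of $e_\la$ over $\gamma$ are the numbers
\begin{equation}\label{gp}
\int_\gamma e_\la(\gamma(s))\,e^{-i\nu s}\,ds,\qquad \nu\in 2\pi|\gamma|^{-1}\Z .
\end{equation}
For $\nu=0$ they are bounded, by work of Good \cite{Good}, Hejhal \cite{Hej} and Zelditch \cite{ZelK}. Boundedness in the range $|\nu|\le c\la$, $c<1$, is due to Reznikov \cite{Rez} for geodesics and circles and to Xi \cite{XiInner} in general. Much more is expected.

\begin{conjecture}[\cite{Rez}; see also \cite{WX}]\label{conj}
If $\gamma$ is a closed geodesic or a geodesic circle and $c<1$, then \eqref{gp} is $O(\la^{-1/2+\eps})$ for $|\nu|\le c\la$ and every $\eps>0$.
\end{conjecture}

Chen and Sogge \cite{CS} showed that geodesic periods tend to zero. Sogge, Xi and Zhang \cite{SXZ} obtained the rate $(\log\la)^{-1/2}$, which was extended to other curves by Wyman \cite{Wym} and to nonzero frequencies on geodesics by Xi \cite{XiGP}. Wyman and Xi then combined the two extensions. Their theorem holds in nonpositive curvature, and on a hyperbolic surface it reads as follows. We write $\kappa$ for the geodesic curvature of $\gamma$.

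\begin{theorem}[\cite{WX}]\label{thm WX}
The integral \eqref{gp} is $O((\log\la)^{-1/2})$ if $|\nu|/\la\le c<1$ and $|\kappa|$ stays a fixed distance away from $\sqrt{1-\nu^2/\la^2}$.
\end{theorem}

For $\nu=0$, Canzani and Galkowski \cite{CG} removed the condition on $\kappa$. These logarithmic bounds come from following waves for a time comparable to $\log\la$, which cannot save a power of $\la$.

Power savings are known for special curves on arithmetic surfaces. Let $F\subset\R$ be a totally real number field, and let $B\subset M_2(\R)$ be a quaternion division algebra over $F$ that is split at this real place and ramified at all other real places. Fix a maximal order $\cO\subset B$ and a nonzero ideal $\mathfrak n\subset\cO_F$, and put
\[
\Gamma=\{g\in\cO:\ \det g=1,\ g\equiv1 \bmod \mathfrak n\cO\}.
\]

\begin{definition}
A compact hyperbolic surface $M=\Gamma'\backslash\mathbb H$ is a congruence surface if $\Gamma'$ contains such a group $\Gamma$. We call $e_\la$ a Hecke--Maass eigenfunction if its lift to $\Gamma\backslash\mathbb H$ is an eigenfunction of the Hecke operators $S_\ell$ recalled in \S\ref{sec amp}.
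\end{definition}

Every Hecke--Maass form in the usual sense has this property. For $F=\mathbb Q$, Iwaniec and Sarnak \cite{IS} proved by amplification that
\begin{equation}\label{IS}
\|e_\la\|_{L^\infty(M)}\le C_\eps\la^{5/12+\eps}.
\end{equation}
By the mean value property, \eqref{IS} is equivalent to the bound $O(\la^{-1/12+\eps})$ for periods over geodesic circles with radii in $[1,2]$. Marshall carried the method over to geodesics, again for $F=\mathbb Q$.

\begin{theorem}[{\cite[Theorem 1.3]{Mar}}]\label{thm Mar}
Let $\gamma$ be a unit geodesic segment, $b$ a smooth cutoff on it, and $e_\la$ a Hecke--Maass form. Then $\int b(s)e_\la(\gamma(s))e^{-i\nu s}ds$ is $O(\la^{-1/12+\eps})$ for $\nu=0$, and $O(\la^{-1/18+\eps})$ for $|\nu|/\la$ in a compact subset of $(0,1)$.
\end{theorem}

Circles and geodesics are orbits of one-parameter subgroups. Both proofs count the Hecke elements close to that subgroup by means of binary quadratic forms. A general curve has no such subgroup. It need not be algebraic, and it may have contact of high order with horocycles or with its own translates. Our main result is that the saving of Iwaniec and Sarnak nevertheless holds on every smooth curve.

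\begin{theorem}[Main Theorem]\label{main}
Let $e_\la$ be a Hecke--Maass eigenfunction on a compact congruence surface $M$. Let $\gamma$ be any smooth unit-speed curve in $M$, and let $b$ be smooth and compactly supported in its open parameter interval. Then for every $\eps>0$ and every $\nu\in\R$,
\begin{equation}\label{main bound}
\Big|\int b(s)\,e_\la(\gamma(s))\,e^{-i\nu s}\,ds\Big|
\le C\la^{-\frac1{12}+\eps}\Big(\big(1-\nu^2/\la^2\big)_++\la^{-\frac23}\Big)^{-\frac14}.
\end{equation}
The same bound holds for the generalized periods \eqref{gp} over a closed curve, and with the normal derivative $\la^{-1}\partial_ne_\la$ in place of $e_\la$. The constant depends only on $M$, $\eps$, the length of $\gamma$, and bounds for finitely many derivatives of $b$ and $\kappa$, their number depending on $\eps$.
\end{theorem}

Thus the generalized periods are $O(\la^{-1/12+\eps})$ for $|\nu|\le c\la$. For Hecke--Maass eigenfunctions this replaces the logarithm in Theorem \ref{thm WX} by a power and removes the hypothesis on $\kappa$. It also improves $1/18$ to $1/12$ in Theorem \ref{thm Mar} and covers the range $0<|\nu|=o(\la)$ missing there. At the glancing frequency $\nu=\la$ we get $\la^{1/12+\eps}$, whereas the restriction theorems of \cite{BGT} give $\la^{1/4}$ in general and $\la^{1/6}$ when $\kappa$ does not vanish.

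\begin{remark}
Theorem \ref{main} contains \eqref{IS}, so a saving larger than $1/12$ with the same uniformity would improve the Iwaniec--Sarnak exponent. We do not reach the exponent of Conjecture \ref{conj}, and we prove nothing about non-arithmetic surfaces. For closed geodesics and circles about CM points one can also use $L$-functions, and we claim no improvement over that approach.
\end{remark}

The linear phase $\nu s$ plays no special role.

\begin{corollary}\label{cor phase}
In the setting of Theorem \ref{main}, let $\psi$ be smooth and real-valued with $|\psi'|\le c<1$. Then
\[
\Big|\int b(s)\,e_\la(\gamma(s))\,e^{-i\la\psi(s)}\,ds\Big|\le C\la^{-\frac1{12}+\eps}.
\]
\end{corollary}

In \cite{WX}, weak convergence of $e_\la|_\gamma$ to zero in $L^2(\gamma)$ is obtained on circles along a subsequence of density one. In a weaker topology we get a polynomial rate for the whole sequence and for every curve.

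\begin{corollary}\label{cor weak}
Let $M$ and $e_\la$ be as above. For every smooth closed curve $\gamma$ and every domain $\Omega\subset M$ with smooth boundary,
\[
\|e_\la\|_{H^{-1/2}(\gamma)}\le C\la^{-\frac1{12}+\eps},\qquad \Big|\int_\Omega e_\la\,dV\Big|\le C\la^{-\frac{13}{12}+\eps}.
\]
\end{corollary}

The proof passes to the microlocal lift of $e_\la$, in the form going back to Zelditch \cite{Zel87}, Wolpert \cite{Wol} and Lindenstrauss \cite{Lin}, and bounds its $L^1$ norm along curves in phase space. We use the amplifier of \cite{IS} and apply it to nonnegative functions on tubes, as Bourgain and Lindenstrauss \cite{BL} and Silberman and Venkatesh \cite{SV} do. Those papers, and also \cite{Mar} and the recent work of Hou and Huang \cite{HH}, bound the mass near a single geodesic. Here we must handle a one-parameter family of geodesics at once.

The new ingredient is Proposition \ref{incidence}, which bounds the total overlap of such a family with its translates. It uses only one property of the Hecke elements: they are separated with respect to the indefinite form $\det(g-g')$. This property is invariant under left and right translations. We can therefore rescale along the geodesic flow, and this is why the curves excluded from Theorem \ref{thm WX} cause no loss.

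In \S\ref{sec red} we reduce Theorem \ref{main} to two propositions. The easier one is proved in \S\ref{sec transport}. The incidence bound is proved in \S\ref{sec inc}. In \S\ref{sec amp} we combine it with amplification to prove the other proposition, and then we prove the corollaries. The appendix constructs a partition of unity.

We write $x\lesssim y$ for $|x|\le Cy$, with $C$ as in Theorem \ref{main}, and $x\asymp y$ if $x\lesssim y\lesssim x$. We may assume that $\la$ is large and $\eps$ is small. Throughout,
\[
\delta=\la^{-1/2},\qquad N=\lceil 4/\eps\rceil .
\]

\section{The Microlocal Lift and Reduction to Two Estimates}\label{sec red}

Let $G=SL_2(\R)$ and $X=\Gamma\backslash G$. We regard $e_\la$ as the function $g\mapsto e_\la(g\cdot i)$ on $X$, and scale Haar measure so that this lift preserves $L^2$ norms. Set
\[
H=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
U_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
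U_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
and $V=\frac12(U_++U_-)$, $W=\frac12(U_+-U_-)$, $k_\alpha=e^{\alpha W}$. As left-invariant vector fields, $H$ generates the geodesic flow and $W$ the rotation of unit tangent vectors.

The right translates of $e_\la$ span a unitary principal series representation; see \cite{GGPS}, or \cite{Rez} for its use in the study of periods. In the circle model this means the following. With $\T=\R/2\pi\Z$, there is an isometry $\iota$ from $L^2(\T,d\theta/2\pi)$ onto the closed span of these translates, with $\iota(1)=e_\la$. It takes smooth functions to smooth functions, and under it the vector fields become
\begin{equation}\label{model}
H=z\cos\theta+\sin\theta\,\partial_\theta,\qquad
V=-z\sin\theta+\cos\theta\,\partial_\theta,\qquad
W=-\partial_\theta,
\end{equation}
where $z=\frac12+i\la$. Sobolev embedding on the compact three-manifold $X$ gives the crude bound
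\begin{equation}\label{crude}
\|\iota(f)\|_{L^\infty(X)}\lesssim\la^2\|f\|_{C^2(\T)}.
\end{equation}

Fix an even nonnegative $w_0\in C_c^\infty(-1,1)$ with integral $1$. Let $w(\theta)=\delta^{-1}w_0(\theta/\delta)$, and define the microlocal lift of $e_\la$ by
\[
\Psi=\delta^{1/2}\iota(w).
\]
Then $\|\Psi\|_{L^2}\asymp1$. Since $k_\alpha$ acts on $\T$ by translation,
\begin{equation}\label{superpose}
\iota(f*w)(g)=\la^{1/4}\int_\T f(\alpha)\,\Psi(gk_\alpha)\,d\alpha .
\end{equation}
All of the arithmetic is contained in the next estimate.

\begin{proposition}\label{restriction}
Let $u:[0,1]\to G$ be smooth, and write $u^{-1}u'=rH+pU_++qU_-$. Then
\[
\int_0^1|\Psi(u(s))|\,\big(|p(s)|+|q(s)|+\delta\big)^{1/3}\,ds\lesssim\la^{1/6+\eps}.
\]
The constant depends only on $M$, $\eps$ and bounds for finitely many derivatives of $r,p,q$.
\end{proposition}

The quantity $|p|+|q|$ is the speed of $u$ transverse to the geodesic flow. Taking $u(s)=gk_{2\pi s}$ and using \eqref{superpose}, we get
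\begin{equation}\label{sup}
\|\iota(f*w)\|_{L^\infty(X)}\lesssim\la^{5/12+\eps}\|f\|_{L^\infty(\T)},
\end{equation}
which for $f=1$ is \eqref{IS}.

We now turn to Theorem \ref{main}. By a fixed partition of unity we may assume, also for closed curves, that $\gamma$ is defined on $[0,1]$ and $b\in C_c^\infty(0,1)$. Reversing $\gamma$ if necessary, we assume $\nu\ge0$. Lift the unit tangent vector of $\gamma$ to a curve $g(s)$ in $G$. With a suitable sign convention for $\kappa$,
\begin{equation}\label{frenet}
g^{-1}g'=H+\kappa W .
\end{equation}
For $f\in C_c^\infty((0,1)\times\T)$ put
\[
\cP(f)=\int e^{-i\nu s}\,\iota\big(f(s,\cdot)\big)(g(s))\,ds .
\]
The normal derivative along $\gamma$ is $\pm V$, and $V1=-z\sin\theta$. Let $\phi(\theta)$ be either $1$ or $\sin\theta$. Then $\phi*w$ is $\phi$ times a constant in $[\frac12,1]$, so it suffices to bound $\cP(b\cdot(\phi*w))$.

Apply Lemma \ref{partition} of the appendix to $\kappa$. This writes $b$ as a sum of $O(\la^\eps)$ functions $b_I$, supported in intervals $I$, with $|b_I^{(j)}|\lesssim|I|^{-j}$ for $j\le N$. By \eqref{sup}, an interval with $|I|\le4/\la$ contributes $O(\la^{-1/2})$, which is acceptable. For each remaining interval there is a number $K$ with $\delta\le K\lesssim1$ such that
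\begin{equation}\label{kappa}
|\kappa|+\delta\asymp K,\qquad |\kappa^{(j)}|\lesssim K|I|^{-j}\quad(j\le N)\qquad\text{on }I.
\end{equation}
Fix such an interval.

Only geodesics that cross $\gamma$ at an angle close to $\pm\alpha_0$ should contribute, where
\[
\alpha_0=\arccos\big(\min(\nu/\la,1)\big)\in[0,\pi/2].
\]
Let $D(\theta)$ be the distance in $\T$ from $\theta$ to $\{\pm\alpha_0\}$. Put $m=K+\alpha_0$, and define positive numbers $\tau_1,\tau_2,\tau$ by
\begin{equation}\label{tau}
\la\tau_1^2(\tau_1+\alpha_0)=m,\qquad \la\tau_2(\tau_2+\alpha_0)=|I|^{-1},\qquad \tau=\la^\eps\max(\tau_1,\tau_2).
\end{equation}
Since $m\ge\delta+\alpha_0$, we have $\tau_1\ge\delta$. Choose a smooth $\chi:\T\to[0,1]$ that equals $1$ where $D\le2\tau$, vanishes where $D\ge3\tau$, and satisfies $|\chi^{(j)}|\lesssim\tau^{-j}$. Split $b_I\cdot(\phi*w)$ into a resonant and a nonresonant part,
\[
f_{\rm res}=b_I\cdot\big((\chi\phi)*w\big),\qquad f_{\rm non}=b_I\cdot\big(((1-\chi)\phi)*w\big).
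\]

\begin{proposition}\label{nonresonant}
We have $|\cP(f_{\rm non})|\lesssim\la^{-1}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Propositions \ref{restriction} and \ref{nonresonant}]
By \eqref{superpose},
\[
|\cP(f_{\rm res})|\lesssim\la^{1/4}\int_{D(\alpha)\le3\tau}\int_I|\Psi(g(s)k_\alpha)|\,ds\,d\alpha .
\]
By \eqref{frenet}, the curve $u(s)=g(s)k_\alpha$ satisfies
\begin{equation}\label{pq}
u^{-1}u'=\cos\alpha\,H+\tfrac12(\sin\alpha+\kappa)U_++\tfrac12(\sin\alpha-\kappa)U_- ,
\end{equation}
so $|p|+|q|=\max(|\kappa|,|\sin\alpha|)$. Reparametrizing $I$ by $[0,1]$ multiplies the coefficients by $|I|\le1$ and keeps their derivatives bounded. Hence Proposition \ref{restriction} and \eqref{kappa} give
\[
\int_I|\Psi(g(s)k_\alpha)|\,ds\lesssim\la^{1/6+\eps}|I|^{2/3}\big(K+|\sin\alpha|\big)^{-1/3}.
\]

Next,
\[
\int_{D(\alpha)\le3\tau}\big(K+|\sin\alpha|\big)^{-1/3}d\alpha\lesssim\tau(m+\tau)^{-1/3}.
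\]
Indeed, if $\tau<\alpha_0/6$ then $|\sin\alpha|\asymp\alpha_0$ on the domain of integration. Otherwise the domain lies in $|\alpha|\le9\tau$, the integral is $O(\min(\tau K^{-1/3},\tau^{2/3}))$, and $K+\tau\asymp m+\tau$. Therefore
\[
|\cP(f_{\rm res})|\lesssim\la^{5/12+2\eps}\max(Y_1,Y_2),\qquad Y_i=|I|^{2/3}\tau_i(m+\tau_i)^{-1/3}.
\]
We claim that
\begin{equation}\label{Y}
Y_1,\ Y_2\lesssim\min\big(\la^{-1/3},\ \la^{-1/2}\alpha_0^{-1/2}\big).
\end{equation}
For $Y_1\le\tau_1m^{-1/3}$ this follows from $\tau_1\le(m/\la)^{1/3}$, $\tau_1\le(m/(\la\alpha_0))^{1/2}$ and $m\lesssim1$. For $Y_2$, the inequality $\tau_2\le(\la|I|)^{-1/2}$ gives $Y_2\le(|I|\tau_2)^{2/3}\le\la^{-1/3}$. Also, by \eqref{tau},
\[
Y_2\le|I|^{1/2}\tau_2(\alpha_0+\tau_2)^{-1/3}=\la^{-1/2}\tau_2^{1/2}(\alpha_0+\tau_2)^{-5/6}\le\la^{-1/2}\alpha_0^{-1/3}.
\]
This proves \eqref{Y}, and so
\[
|\cP(f_{\rm res})|\lesssim\la^{-1/12+2\eps}\min\big(\la^{1/6},\alpha_0^{-1/2}\big).
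\]
Finally, $\alpha_0^2\asymp(1-\nu^2/\la^2)_+$. We add the nonresonant parts, sum over the $O(\la^\eps)$ intervals and rename $\eps$ to obtain \eqref{main bound}.
\end{proof}

Note from \eqref{pq} that the curvature hypothesis of Theorem \ref{thm WX} says that neither $p$ nor $q$ vanishes when $\alpha=\pm\alpha_0$. Proposition \ref{restriction} involves only $|p|+|q|$.

\section{A Transport Identity and Proof of Proposition \ref{nonresonant}}\label{sec transport}

Let $\omega(\theta)=\cos\theta-\nu/\la$. For $h\in C_c^\infty((0,1)\times\T)$, the $s$-derivative of $e^{-i\nu s}\iota(h(s,\cdot))(g(s))$ has integral zero. By \eqref{model} and \eqref{frenet}, this says that
\begin{equation}\label{transport}
\cP\Big(i\la\omega h+\partial_sh+(\sin\theta-\kappa)\partial_\theta h+\tfrac12\cos\theta\,h\Big)=0 .
\end{equation}
If $\omega\ne0$ on the support of $f$, we take $h=f/(i\la\omega)$ and obtain $\cP(f)=\cP(Zf)$, where
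\[
Zf=i\big(\partial_s-\kappa\,\partial_\theta-\tfrac12\cos\theta\big)\Big(\frac f{\la\omega}\Big)+i\,\partial_\theta\Big(\frac{f\sin\theta}{\la\omega}\Big).
\]

\begin{proof}[Proof of Proposition \ref{nonresonant}]
We may assume $\tau\le\pi/2$, since otherwise $\chi=1$. As $\tau\ge\delta$, the function $f=f_{\rm non}$ is supported in $I\times\{D\ge\tau\}$, and
\begin{equation}\label{class}
|\partial_s^k\partial_\theta^jf|\lesssim|I|^{-k}\tau^{-j}\qquad(k\le N).
\end{equation}
For $|\theta|\le\pi$ we have
\[
|\omega|\ge|\cos\theta-\cos\alpha_0|=2\Big|\sin\frac{|\theta|-\alpha_0}2\,\sin\frac{|\theta|+\alpha_0}2\Big|\gtrsim D(D+\alpha_0).
\]
Moreover $|\omega'|\le D+\alpha_0$, and $|\omega^{(j)}|\le1$ for $j\ge2$. Thus $|\omega^{(j)}/\omega|\lesssim D^{-j}$ for $j\ge1$. On the set $D\ge\tau$ it follows that
\[
\Big|\partial_\theta^j\frac1\omega\Big|\lesssim\frac{\tau^{-j}}{\tau(\tau+\alpha_0)},\qquad
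\Big|\partial_\theta^j\frac{\sin\theta}\omega\Big|\lesssim\tau^{-j-1}.
\]
Together with \eqref{kappa}, this shows that each application of $Z$ uses up one $s$-derivative and multiplies the bounds \eqref{class} by a constant times
\[
\frac{|I|^{-1}+K\tau^{-1}}{\la\tau(\tau+\alpha_0)}+\frac1{\la\tau^2}.
\]
By \eqref{tau} and $\tau_1\ge\delta$, this factor is at most $3\la^{-\eps}$. Hence by \eqref{crude},
\[
|\cP(f)|=|\cP(Z^Nf)|\lesssim\la^2\tau^{-2}\la^{-N\eps}\le\la^{-1}.\qedhere
\]
\end{proof}

\section{Incidence Bounds for Spaced Sets}\label{sec inc}

This section uses no arithmetic. The letters $a,b,c,d$ now denote the entries of a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$.

\begin{definition}
Let $Q\ge1$. A set $\cR\subset G$ is $Q$-spaced if $|\det(g-g')|\ge Q^{-2}$ for all distinct $g,g'\in\cR$.
\end{definition}

If $\cR$ is $Q$-spaced, then so is $g_1\cR g_2$ for all $g_1,g_2\in G$.

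\begin{lemma}\label{box}
Let $J\subset[C^{-1},C]$ be an interval, and let $x,y>0$ with $xy\le C$. A $Q$-spaced set has
\[
O_C\big((1+Q|J|)(1+Q^2xy)\big)
\]
elements with $a\in J$, $|b|\le x$ and $|c|\le y$.
\end{lemma}

\begin{proof}
Conjugating by a diagonal matrix, we may replace both $x$ and $y$ by $\sqrt{xy}$. On the resulting box, $d=(1+bc)/a$ is a Lipschitz function of $(a,b,c)$, with constant $O_C(1)$. Hence $|\det(g-g')|\lesssim|(a,b,c)-(a',b',c')|^2$. The points $(a,b,c)$ are therefore at mutual distance $\gtrsim Q^{-1}$, and there are $O((1+Q|J|)(1+Q\sqrt{xy})^2)$ of them.
\end{proof}

For $C\ge1$ define the tube
\[
\cT_C=\big\{g\in G:\ a,d\in[C^{-1},C],\ \ |b|,|c|\le C\delta\big\}.
\]
It has Haar measure $O_C(\delta^2)$. For large $\la$ we have $\cT_C\cT_C^{-1}\subset\cT_{C'}$, with $C'$ depending only on $C$.

We consider curves $u:[0,1]\to G$ with $u^{-1}u'=pU_++qU_-$ for which there are numbers $P,R$ with $\delta\le P,R\lesssim1$ and
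\begin{equation}\label{regular}
|p|+\delta\asymp P,\qquad |p'|\lesssim P,\qquad |q|+\delta\asymp R,\qquad |q'|\lesssim R .
\end{equation}
No relation between $P$ and $R$ is assumed. For $g\in G$ let
\[
E_g=\big\{(s,t)\in[0,1]^2:\ u(s)^{-1}g\,u(t)\in\cT_C\big\}.
\]

\begin{proposition}\label{incidence}
If $u$ satisfies \eqref{regular} and $\cR$ is $Q$-spaced, then
\[
\sum_{g\in\cR}|E_g|\lesssim\Big(\frac{Q\delta}{P+R}+Q^3\delta^2\Big)\log\la .
\]
The constant depends only on $C$ and the constants in the hypotheses on $u$.
\end{proposition}

The first term is the contribution of $Q$ elements that carry the curve to itself. The second is the contribution of $Q^3$ uniformly distributed elements. The point is that tangencies of intermediate order add only a logarithm.

\begin{proof}
Conjugation by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ preserves $\cT_C$ and exchanges $P$ and $R$, so we assume $P\ge R$. Cut $[0,1]^2$ into $n^2$ equal squares, where
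\[
n=\Big\lceil C_0\min\big(Q,\sqrt{R/\delta}\,\big)\Big\rceil
\]
and $C_0$ is a large constant. Fix one square $\square$, with center $(s_0,t_0)$. Call $g\in\cR$ \emph{active} if $E_g$ meets $\square$. Let $a,b,c,d$ be the entries of $u(s)^{-1}gu(t)$, viewed as functions of $(s,t)$.

\smallskip
\emph{Step 1: size of the entries.} A diagonal conjugation makes both $p$ and $q$ of size $O(\sqrt{PR})$. Solving the equation for $u$ and conjugating back, we find for $|s-s'|\le1/n$ that
\[
u(s)^{-1}u(s')=\begin{pmatrix}1+O(1/n)&O(P/n)\\O(R/n)&1+O(1/n)\end{pmatrix}.
\]
Let $g$ be active. Starting from a point of $E_g\cap\square$, we see that $a$ and $d$ vary by $O(1/n)$ on $\square$, and that $|b|\lesssim\delta+P/n$ and $|c|\lesssim\delta+R/n$ there. These constants do not depend on $C_0$, so we can fix $C_0$ so large that $a,d\in[(2C)^{-1},2C]$ on $\square$. From now on constants may depend on $C_0$. The choice of $n$ gives
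\begin{equation}\label{n}
n\lesssim Q,\qquad n^2\delta\lesssim R,\qquad \Lambda:=1+\frac{Q^2PR}{n^2}\lesssim1+Q^2P\delta .
\end{equation}
In particular $|b|\lesssim P/n$ and $|c|\lesssim R/n$ on $\square$. We apply Lemma \ref{box} to $u(s_0)^{-1}\cR u(t_0)$. For $\eta\gtrsim1/n$ and any interval $J$ of length $O(\eta)$, it gives
\begin{equation}\label{count}
\#\{g\text{ active}:\ a(s_0,t_0)\in J\}\lesssim Q\eta\Lambda .
\end{equation}

\smallskip
\emph{Step 2: a bound for every active $g$.} Differentiating $u(s)^{-1}gu(t)$, we get
\begin{equation}\label{jacobi}
\frac{\partial(b/P,\ c/R)}{\partial(s,t)}=
\begin{pmatrix}-p(s)d/P&p(t)a/P\\-q(s)a/R&q(t)d/R\end{pmatrix}.
\end{equation}
If $P/\delta$ exceeds a large constant, then $|\partial_sb|\gtrsim P$ on $\square$. For each $t$, the condition $|b|\le C\delta$ then confines $s$ to an interval of length $O(\delta/P)$. This conclusion is trivial if $P\lesssim\delta$. Hence in all cases
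\begin{equation}\label{tangent}
|E_g\cap\square|\lesssim\frac\delta{Pn}.
\end{equation}
If $R\lesssim\delta$, then $n\lesssim1$, and the proposition follows from \eqref{tangent}, \eqref{n} and \eqref{count} with $\eta=1$. So we assume that $R/\delta$ exceeds a large constant. Then $|p|\asymp P$ and $|q|\asymp R$, and neither function changes sign.

\smallskip
\emph{Step 3: a better bound for transverse $g$.} The entries of \eqref{jacobi} are bounded, and they vary by $O(1/n)$ on $\square$. Let $j_g$ be the determinant of \eqref{jacobi} at $(s_0,t_0)$. If $j_g\neq0$, the inverse matrix there has norm $O(1/|j_g|)$. So if $|j_g|\ge C_1/n$ with $C_1$ large, the map $(s,t)\mapsto(b/P,c/R)$ is injective on $\square$, with Jacobian comparable to $|j_g|$. It sends $E_g\cap\square$ into a rectangle of area $O(\delta^2/(PR))$. Thus
\begin{equation}\label{transverse}
|E_g\cap\square|\lesssim\frac{\delta^2}{PR\,|j_g|}\qquad\text{if }|j_g|\ge C_1/n .
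\end{equation}

\smallskip
\emph{Step 4: few elements are nearly tangent.} Since $d=(1+bc)/a=a^{-1}+O(1/n)$, we have at $(s_0,t_0)$
\[
j_g=\sigma_1a^2-\sigma_2a^{-2}+O(1/n),\qquad
\sigma_1=\frac{p(t_0)q(s_0)}{PR},\quad \sigma_2=\frac{p(s_0)q(t_0)}{PR}.
\]
The numbers $\sigma_1,\sigma_2$ do not depend on $g$, have the same sign, and satisfy $|\sigma_i|\asymp1$. Hence $a\mapsto\sigma_1a^2-\sigma_2a^{-2}$ has derivative of absolute value $\asymp1$ on $[(2C)^{-1},2C]$. For $\eta\ge1/n$, the condition $|j_g|\le\eta$ therefore places $a(s_0,t_0)$ in a fixed interval of length $O(\eta)$. By \eqref{count}, it holds for $O(Q\eta\Lambda)$ active elements.

\smallskip
We use \eqref{tangent} when $|j_g|<C_1/n$, and \eqref{transverse} in each of the $O(\log\la)$ remaining dyadic ranges of $|j_g|$. This gives
\[
\sum_{g\in\cR}|E_g\cap\square|\lesssim\frac{Q\Lambda}n\cdot\frac\delta{Pn}+Q\Lambda\frac{\delta^2}{PR}\log\la
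\lesssim\frac1{n^2}\cdot\frac{Q\delta}P\,\Lambda\log\la ,
\]
where the last step uses $n^2\delta\lesssim R$. Summing over the $n^2$ squares and inserting the bound for $\Lambda$ from \eqref{n} completes the proof.
\end{proof}

\section{Amplification and Proof of Proposition \ref{restriction}}\label{sec amp}

We first recall the Hecke operators. Let $k=[F:\mathbb Q]$, and let $\Nm$ be the norm from $F$ to $\mathbb Q$. Consider the prime ideals of $\cO_F$ that are unramified in $B$ and have a totally positive generator $\ell\equiv1\bmod\mathfrak n$. Fix one such generator for each of them. By Dirichlet's unit theorem, we may choose it so that all its conjugates are $\asymp(\Nm\ell)^{1/k}$. Let $\cL$ be the set of these $\ell$ with $L\le\Nm\ell\le2L$. By the prime ideal theorem for ray classes, $\#\cL\asymp L/\log L$ for large $L$.

Call $\beta\in\cO$ primitive if it lies in $\mathfrak p\cO$ for no prime ideal $\mathfrak p$. When $n$ is a product of our generators, put
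\[
\cR(n)=\big\{\beta/\sqrt n:\ \beta\in\cO\text{ primitive},\ \det\beta=n,\ \beta\equiv1\bmod\mathfrak n\cO\big\}\subset G,
\]
and
\[
S_nf(x)=\sum_{g\in\Gamma\backslash\cR(n)}f(gx).
\]
Thus $\cR(1)=\Gamma$. The sets $\cR(n)$ are pairwise disjoint, because proportional primitive elements differ by a unit of $\cO_F$.

By the norm theorem and strong approximation (see \cite[Chapters 14 and 28]{Voi}), $\beta\mapsto\cO\beta$ identifies $\Gamma\backslash\cR(n)$ with the primitive left ideals of reduced norm $n\cO_F$. Hence $S_{\ell^j}$ is the sum over the sphere of radius $j$ in a tree of degree $\Nm\ell+1$. The operators $S_n$ are self-adjoint on $L^2(X)$ and commute with right translations. They satisfy $S_nS_{n'}=S_{nn'}$ for coprime $n,n'$, and
\begin{equation}\label{hecke}
S_\ell^2=S_{\ell^2}+\Nm\ell+1,\qquad
S_{\ell^2}^2=S_{\ell^4}+(\Nm\ell-1)S_{\ell^2}+\Nm\ell(\Nm\ell+1).
\end{equation}

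\begin{lemma}\label{spacing}
Let $\ell,\ell'$ range over $\cL$, with $\ell=\ell'$ allowed.
\begin{enumerate}
\item[(i)] The sets $\Gamma$, $\bigcup\cR(\ell^2)$ and $\bigcup\cR(\ell^2\ell'^2)$ are $O(1)$-, $O(L)$- and $O(L^2)$-spaced, respectively.
\item[(ii)] The set $\bigcup\cR(\ell\ell')$ is a union of $O(L)$ sets, each of which is $O(L)$-spaced.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonzero elements of $B$ have nonzero determinant, since $B$ is a division algebra. At the other $k-1$ real places, the reduced norm is a positive definite quadratic form.

(i) Let $g=\beta/n\in\cR(n^2)$ and $g'=\beta'/n'\in\cR(n'^2)$ be distinct. Both lie in $B$. With the bar denoting quaternion conjugation,
\[
\det(g-g')=2-\frac{\tr(\bar\beta\beta')}{nn'}
\]
is a nonzero element of $(nn')^{-1}\cO_F$. Its other conjugates lie in $[0,4]$. Hence $|\det(g-g')|\ge4^{1-k}/\Nm(nn')$, which gives (i).

(ii) Let $g=\beta/\sqrt n$ and $g'=\beta'/\sqrt{n'}$ be distinct elements of the union. All conjugates of $n$ and $n'$ are $\asymp L^{2/k}$. So $\det(\beta-\beta')$ is a nonzero element of $\cO_F$ whose other conjugates are $O(L^{2/k})$, and therefore $|\det(\beta-\beta')|\gtrsim L^{2/k-2}$. On the other hand,
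\[
\det(\beta-\beta')=(\sqrt n-\sqrt{n'})^2+\sqrt{nn'}\det(g-g').
\]
If $|\sqrt n-\sqrt{n'}|\le c_0L^{1/k-1}$ with $c_0$ small, it follows that $|\det(g-g')|\gtrsim L^{-2}$. The possible values of $\sqrt n$ are covered by $O(L)$ intervals of this length.
\end{proof}

\begin{lemma}\label{amplify}
Let $u$ satisfy \eqref{regular}, and put $A=\delta^{-1}(P+R)^{-1}$. If $\Phi\in L^2(X)$ is an eigenfunction of every $S_\ell$, then
\[
\delta^{-2}\int_0^1\int_{\cT_C}|\Phi(u(s)h)|\,dh\,ds\lesssim A^{1/3}(\log\la)^2\,\|\Phi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Assume $\|\Phi\|_{L^2}=1$. The left side equals $\langle|\Phi|,f\rangle$, where
\[
f(x)=\sum_{g\in\Gamma}f_0(gx),\qquad f_0(x)=\delta^{-2}\int_0^1\mathbf 1_{\cT_C}\big(u(s)^{-1}x\big)\,ds .
\]
Unfolding gives
\[
\langle S_nf,f\rangle=\sum_{g\in\cR(n)}\int_Gf_0(gx)f_0(x)\,dx .
\]
The set $g^{-1}u(s)\cT_C\cap u(t)\cT_C$ has measure $O(\delta^2)$, and it is empty unless $u(s)^{-1}gu(t)\in\cT_{C'}$. By Proposition \ref{incidence}, every $Q$-spaced set $\cR$ therefore satisfies
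\begin{equation}\label{energy}
\sum_{g\in\cR}\int_Gf_0(gx)f_0(x)\,dx\lesssim\mathcal E(Q):=(QA+Q^3)\log\la .
\end{equation}
Expanding the squares by \eqref{hecke}, and using Lemma \ref{spacing} and \eqref{energy}, we obtain
\begin{align}
\label{first}\Big\|\sum_{\ell\in\cL}S_\ell f\Big\|^2&\lesssim L\,\mathcal E(L)+L^2\mathcal E(1)\lesssim(L^2A+L^4)\log\la,\\
\label{second}\Big\|\sum_{\ell\in\cL}S_{\ell^2}f\Big\|^2&\lesssim\mathcal E(L^2)+L\,\mathcal E(L)+L^3\mathcal E(1)\lesssim(L^3A+L^6)\log\la .
\end{align}

Let $S_n\Phi=\mu(n)\Phi$. By \eqref{hecke}, $\mu(\ell)^2-\mu(\ell^2)=\Nm\ell+1$. So for each $\ell\in\cL$, either $|\mu(\ell)|\ge\sqrt{L/2}$ or $|\mu(\ell^2)|\ge L/2$. Since $|\mu(n)||\Phi|\le S_n|\Phi|$ pointwise, in both cases
\[
|\Phi|\le2\big(L^{-1/2}S_\ell+L^{-1}S_{\ell^2}\big)|\Phi| .
\]
We average this over $\cL$ and pair it with $f\ge0$. By self-adjointness, the Cauchy--Schwarz inequality, \eqref{first} and \eqref{second},
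\[
\langle|\Phi|,f\rangle^2\lesssim\frac{(\log L)^2}{L^2}\Big(\frac{L^2A+L^4}L+\frac{L^3A+L^6}{L^2}\Big)\log\la
\lesssim\Big(\frac AL+L^2\Big)(\log L)^2\log\la .
\]
Now take $L=A^{1/3}$. This is large, since $\la^{1/2}\lesssim A\le\la$.
\end{proof}

The next lemma bounds $\Psi$ pointwise by averages over tubes.

\begin{lemma}\label{sobolev}
There are $O(1)$ functions $\Phi_i$, each an eigenfunction of every $S_\ell$ with $\|\Phi_i\|_{L^2}\lesssim1$, such that for all $g\in G$,
\[
|\Psi(g)|\lesssim\delta^{-2}\sum_i\int_{\cT_4}|\Phi_i(gh)|\,dh .
\]
\end{lemma}

\begin{proof}
Let the $\Phi_i$ be obtained from $\Psi$ by applying the words of length at most three in
\begin{equation}\label{letters}
H-i\la,\qquad \delta U_+,\qquad \delta U_- .
\end{equation}
They lie in the image of $\iota$, so they have the same Hecke eigenvalues as $e_\la$. By \eqref{model}, these operators act on $\T$ as
\[
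\tfrac12\cos\theta+i\la(\cos\theta-1)+\sin\theta\,\partial_\theta
\qquad\text{and}\qquad -\delta z\sin\theta+(\cos\theta\mp1)\,\delta\partial_\theta .
\]
In the variable $\theta/\delta\in[-1,1]$, their coefficients are bounded with all derivatives. Hence $\|\Phi_i\|_{L^2}\lesssim1$.

For $(x,y,t)\in[0,1]^3$ let $h=e^{\delta xU_+}e^{\delta yU_-}e^{tH}\in\cT_4$, and consider $\zeta(x,y,t)=e^{-i\la t}\Psi(gh)$. Differentiating $\zeta$ in $t$, $y$ and $x$ amounts to applying to $\Psi$ the operators
\[
H-i\la,\qquad \delta e^tU_-,\qquad \delta e^{-t}U_++2\delta^2yH-\delta^3y^2e^tU_- ,
\]
respectively. Since $\delta^2H=\delta^2(H-i\la)+i$, each is a combination of the identity and the operators \eqref{letters}, with coefficients that are bounded with all derivatives. So the derivatives of $\zeta$ of order at most three are $O(\sum_i|\Phi_i(gh)|)$. By the fundamental theorem of calculus in each variable, $|\zeta(0)|$ is bounded by the sum of their $L^1$ norms on the cube. Finally, $dh\asymp\delta^2\,dx\,dy\,dt$.
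\end{proof}

\begin{proof}[Proof of Proposition \ref{restriction}]
Let $\rho(s)=\int_0^sr$ and $u_1=u\,e^{-\rho H}$. Then
\[
u_1^{-1}u_1'=p_1U_++q_1U_-,\qquad p_1=e^\rho p,\quad q_1=e^{-\rho}q .
\]
Since $\rho$ is bounded, $|p_1|\asymp|p|$, $|q_1|\asymp|q|$, and $u(s)\cT_4\subset u_1(s)\cT_C$ for a fixed $C$. Apply Lemma \ref{partition} to $p_1$ and $q_1$. It covers $[0,1]$ by $O(\la^{\eps/2})$ intervals $I$, and it suffices to show that each contributes $O(\la^{1/6}(\log\la)^2)$.

Suppose $|I|>4/\la$, and let $K_1,K_2$ be the numbers that Lemma \ref{partition} attaches to $p_1,q_1$. After $I$ is reparametrized by $[0,1]$, the curve $u_1$ satisfies \eqref{regular} with $P=|I|K_1+\delta$ and $R=|I|K_2+\delta$. Lemmas \ref{sobolev} and \ref{amplify} give
\[
\int_I|\Psi(u(s))|\,ds\lesssim|I|\,\big(\delta|I|(K_1+K_2)\big)^{-1/3}(\log\la)^2 .
\]
This is what we need, because $|p|+|q|+\delta\asymp K_1+K_2$ on $I$ and $\delta^{-1/3}=\la^{1/6}$.

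If $|I|\le4/\la$, the reparametrized curve satisfies \eqref{regular} with $P=R=\delta$. The contribution of $I$ is then $O(|I|\delta^{-2/3}(\log\la)^2)=O(1)$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor phase}]
We again assume $b\in C_c^\infty(0,1)$, and replace $e^{-i\nu s}$ by $e^{-i\la\psi(s)}$ in the definition of $\cP$. Then \eqref{transport} holds with $\omega=\cos\theta-\psi'(s)$. The function $\alpha_0(s)=\arccos\psi'(s)$ is smooth and stays away from $0$ and $\pi$. Put $\tau=\la^\eps\delta$ and
\[
\chi_s(\alpha)=\sum_\pm\chi_0\big((\alpha\mp\alpha_0(s))/\tau\big),
\]
where $\chi_0\in C_c^\infty(-3,3)$ equals $1$ on $[-2,2]$.

On the support of $b\cdot((1-\chi_s)*w)$ we have $|\omega|\gtrsim\tau$, and each derivative in $s$ or $\theta$ costs $\tau^{-1}$. Each application of $Z$ therefore gains $(\la\tau^2)^{-1}=\la^{-2\eps}$. By \eqref{crude}, this part contributes $O(\la^{-1})$.

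By \eqref{superpose}, the remaining part is at most a constant times
\[
\la^{1/4}\sum_\pm\int_{|\alpha|\le3\tau}\int_0^1\big|\Psi\big(g(s)k_{\pm\alpha_0(s)+\alpha}\big)\big|\,ds\,d\alpha .
\]
These curves satisfy \eqref{pq} with the angle $\pm\alpha_0+\alpha$ and with $\kappa\pm\alpha_0'$ in place of $\kappa$. In particular $|p|+|q|\gtrsim1$. Proposition \ref{restriction} gives the bound $\la^{1/4}\tau\la^{1/6+\eps}=\la^{-1/12+2\eps}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor weak}]
By Theorem \ref{main}, the frequencies $|\nu|\le\la/2$ contribute $O(\la^{-1/6+2\eps}\log\la)$ to $\|e_\la\|_{H^{-1/2}(\gamma)}^2$. The others contribute $O(\la^{-1}\|e_\la\|^2_{L^2(\gamma)})$, which is $O(\la^{-1/2})$ by the bound $\|e_\la\|_{L^2(\gamma)}\lesssim\la^{1/4}$ of \cite{BGT}.

For the second estimate, Green's formula gives
\[
\big(\tfrac14+\la^2\big)\int_\Omega e_\la\,dV=-\int_{\partial\Omega}\partial_ne_\la\,ds ,
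\]
and the right side is $O(\la^{11/12+\eps})$ by Theorem \ref{main} with $\nu=0$.
\end{proof}

\section{Appendix}

The following lemma cuts $[0,1]$ into few intervals, on each of which a given smooth function is either small or of constant size. Nothing is assumed about its zeros.

\begin{lemma}\label{partition}
Let $f_1,f_2\in C^\infty([0,1])$ be real-valued. There is a smooth partition of unity $1=\sum_I\chi_I$ on $[0,1]$ with $O(\la^{2/N})$ terms, where $\chi_I$ is supported in an interval $I\subset[0,1]$ and $|\chi_I^{(j)}|\lesssim|I|^{-j}$ for $j\le N$. For each $I$, either $|I|\le4/\la$, or there are $K_1,K_2\ge\delta$ with
\[
|f_i|+\delta\asymp K_i,\qquad |f_i^{(j)}|\lesssim K_i|I|^{-j}\quad(j\le N)\qquad\text{on }I .
\]
The constants depend only on $N$ and the $C^{2N}$ norms of $f_1,f_2$.
\end{lemma}

\begin{proof}
Start with a uniform partition of unity into $O(\la^{1/N})$ functions, supported on intervals $J$ of length $O(\la^{-1/N})$. On each $J$, let $\tilde f_i$ be the Taylor polynomial of $f_i$ of degree $2N-1$ at a point of $J$. Then
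\begin{equation}\label{taylor}
|(f_i-\tilde f_i)^{(j)}|\lesssim\la^{-1}\quad\text{on }J,\qquad j\le N .
\end{equation}

Let $\xi$ be a complex root of a nonzero $\tilde f_i$. Take a dyadic partition of unity in the variable $x=s-\operatorname{Re}\xi$, with one term supported in $|x|\le2/\la$ and the others in the intervals $2^{j-1}/\la\le\pm x\le2^{j+1}/\la$, $j\ge1$. Only $O(\log\la)$ of these meet $J$. Multiply the function attached to $J$ by these partitions, one for each of the at most $4N$ roots. In total we obtain $O(\la^{1/N}(\log\la)^{4N})$ nonzero products.

For each product, let $I$ be the intersection of the intervals of its factors. It is no longer than any of them, so $|\chi_I^{(j)}|\lesssim|I|^{-j}$. Suppose $|I|>4/\la$. Then for every root $\xi$, the distance $|s-\xi|$ varies by a factor of at most $4$ on $I$ and is $\gtrsim|I|$. Factoring $\tilde f_i$, we see that $|\tilde f_i|$ varies by a bounded factor on $I$, and that $|\tilde f_i^{(j)}|\lesssim|\tilde f_i||I|^{-j}$ there. By \eqref{taylor}, the lemma holds with $K_i=\sup_I|\tilde f_i|+\delta$.
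\end{proof}

\end{document}
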